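\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gt}{\mathrm{G}_2}
\newcommand{\dirac}{\slashed{D}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\real}{Re}

\begin{document}

\title[The Realisation Problem]{The Realisation Problem for Associative and Special Lagrangian 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed orientable $3$-manifold admits a generically injective special Lagrangian immersion into a compact, simply connected Calabi--Yau threefold with its Ricci-flat metric. One degenerating family of double covers of the flag threefold serves for all $3$-manifolds. As an application, there is a single compact $7$-manifold in which every closed orientable $3$-manifold is an immersed associative for some torsion-free $\gt$-structure, and in which every rational homology sphere occurs as a rigid one.
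\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The calibrated $3$-folds of a $\gt$-manifold $(M^7,\varphi)$ are its \emph{associative} submanifolds, and those of a Calabi--Yau threefold $X$ are its \emph{special Lagrangians} \cite{HL}. A special Lagrangian in $X$ is associative in $S^1\times X$. By McLean \cite{Mc}, the infinitesimal deformations of a closed associative $Y$ form the kernel of a twisted Dirac operator $\dirac$, the Fueter--Dirac operator. One calls $Y$ \emph{rigid} if all of this kernel is induced by automorphisms of $\varphi$.

Moreno and S\'a Earp \cite{MS} established a Weitzenb\"ock formula for this operator and derived rigidity from curvature bounds. Their examples are $3$-spheres and a $3$-torus. Behind such criteria lies a basic question: \emph{which $3$-manifolds occur as associatives or special Lagrangians, and which occur as rigid ones?} The question also bears on the proposal to count special Lagrangian rational homology spheres \cite{Jo1}.

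If the ambient manifold may be incomplete, there is no restriction. Bryant \cite{Br} embedded every closed oriented real analytic Riemannian $3$-manifold as a special Lagrangian in a germ of a Calabi--Yau threefold, and Robles and Salur \cite{RS} treated the associative case. These constructions use the Cartan--K\"ahler theorem. They do not apply to a compact ambient manifold, whose structure has only finitely many moduli.

In compact manifolds the known examples come from a few sources. Special Lagrangians arise as real loci, which have finitely many topological types in each projective family, as vanishing spheres \cite{HS}, in resolutions of flat orbifolds \cite{Ch}, and in K3 fibrations \cite{CL}. From these one can form coverings and certain connected sums \cite{Jo2}. Associatives such as $S^1\times S^2$, $S^3$, $\R\PP^3$ and $\R\PP^3\#\R\PP^3$ have been constructed in compact manifolds of holonomy $\gt$ \cite{CHNP,Be,DPW}. As far as we know, it has been open whether compactness of the ambient manifold restricts the topology of $Y$ at all. We show that for immersions it does not. All $3$-manifolds in this article are connected.

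\begin{thmA}
There is a family $X_{i\tau}$, $0<\tau<\tau_0$, of smooth, simply connected, polarised Calabi--Yau threefolds, endowed with their Ricci-flat metrics, with the following property. For every closed orientable $3$-manifold $Y$ there is $\tau_Y>0$ such that, for all $0<\tau<\tau_Y$, there is a generically injective special Lagrangian immersion $Y\to X_{i\tau}$.
\end{thmA}

Generically injective means injective outside a proper real analytic subset. In particular these immersions are not multiple covers.

\begin{corB}
There is a compact $7$-manifold $M$ such that every closed orientable $3$-manifold $Y$ is a generically injective immersed associative for some torsion-free $\gt$-structure on $M$, with
$$\dim\ker\dirac=1+b_1(Y).$$
If $Y$ is a rational homology sphere, this associative is rigid.
\end{corB}

Here $M=S^1\times X_{i\tau}$, so the holonomy is $\mathrm{SU}(3)\subset\gt$.

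Section \ref{sec:background} reviews the background and describes the mechanism. The real locus of a nodal Calabi--Yau threefold can have points modelled on a cone over a torus. A real smoothing replaces such a cone by one of two solid tori, according to the sign of the parameter. In an \emph{imaginary} smoothing both solid tori are present at once, and are special Lagrangian of the same phase. We may therefore take any finite covering of the smooth part $L$ of the real locus, and try to close up different sheets in different ways. We say that a closed manifold obtained like this is \emph{carried} by $L$.

In Section \ref{sec:gluing} we prove that every manifold carried by $L$ is special Lagrangian in the nearby imaginary smoothings (Theorem \ref{thm:gluing}). The analysis rests on the theorem of Hein and Sun \cite{HS}, and the gluing of the metric follows the pattern of \cite{BR,HS}. The closest precedent is Chan's simultaneous desingularisation of Calabi--Yau and special Lagrangian $3$-folds \cite{Ch}, which builds on \cite{Jo2} and assumes faster decay than holds for the smoothing of a node. Special Lagrangians with torus cone points in nodal threefolds were used by Imagi \cite{Im}, for K\"ahler metrics which are not Ricci-flat.

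In Section \ref{sec:universal} we construct a threefold with three nodes whose real locus carries \emph{every} closed orientable $3$-manifold. Two of the nodes serve to make coverings of arbitrarily large degree close up to $S^3$. The third lifts to a periodic link in $S^3$, and surgeries on its sublinks give all $3$-manifolds. This is in the spirit of universal links \cite{HLM} and of \cite{CT}, with the difference that no branching is allowed here. Surgery on links of clasped unknots has been studied by Polyak \cite{Po}, and the cancellation that we use is familiar from Habiro's claspers \cite{Ha}.

\section{Special Lagrangians, the Fueter--Dirac operator and real nodes}\label{sec:background}

\subsection{Special Lagrangians as associatives}

Let $(X,\omega,\Omega)$ be a Calabi--Yau threefold, with $\omega^3/6=\frac i8\Omega\wedge\bar\Omega$. An immersion $\iota:Y^3\to X$ is \emph{special Lagrangian}, of phase $\vartheta\in\R$, if
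$$\iota^*\omega=0\quad\text{and}\quad\iota^*\im(e^{-i\vartheta}\Omega)=0 .$$
Then $Y$ is oriented by $\real(e^{-i\vartheta}\Omega)$, and $\{\theta\}\times Y$ is associative for the torsion-free $\gt$-structure
\begin{equation}\label{eq:phi}
\varphi=d\theta\wedge\omega+\real(e^{-i\vartheta}\Omega)\qquad\text{on }S^1\times X .
\end{equation}
Its normal bundle is $\R\oplus T^*Y$, and up to signs $\dirac(f,\eta)=(d^*\eta,\,df+*d\eta)$; see \cite{Ga}. So $\dirac^2$ is the Hodge Laplacian, and for closed $Y$
\begin{equation}\label{eq:ker}
\ker\dirac\cong\R\,\partial_\theta\oplus H^1(Y;\R).
\end{equation}

\subsection{Two solid tori in the deformed conifold}

For $t\in\C$ put
$$V_t=\{z\in\C^4: z_1^2+\dots+z_4^2=t\},\quad \Omega^V_t=\frac{dz_1\wedge dz_2\wedge dz_3}{z_4},\quad r=|z|^{2/3},\quad s=|t|^{1/3}.$$
Thus $r\ge s$ on $V_t$. Throughout, an estimate $A=O(s^ar^b)$ for a tensor includes the same bound for every $r^k\nabla^kA$, with constants independent of $t$.

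By \cite{CO,St}, $V_t$ has a Ricci-flat K\"ahler form $dd^ck_t$. Here $k_0=r^2$ gives a cone metric, $k_t=s^2k(r/s)=r^2+O(s^3r^{-1})$ for $t\neq0$, and the ratio of $(dd^ck_t)^3$ to $i\Omega_t^V\wedge\bar\Omega_t^V$ is a constant independent of $t$. The map
$$\Psi_t(z)=z+\frac{t\,\bar z}{2|z|^2}$$
embeds $V_0\cap\{r\ge s\}$ in $V_t$. It matches complex structures, metrics and volume forms up to $O(s^3r^{-3})$.

The fixed set in $V_0$ of the involution
\begin{equation}\label{eq:sigma}
\sigma(z)=(\bar z_1,\bar z_2,-\bar z_3,-\bar z_4)
\end{equation}
is the cone $\mathcal C=\{(x,iy):x,y\in\R^2,\ |x|=|y|\}$. Its link is a torus. We call the $x$-circle $\alpha$ and the $y$-circle $\beta$ the two \emph{slopes} on this torus. For $t\in i\R\setminus\{0\}$ define
\begin{align*}
H^\alpha_t&=\bigl\{\bigl(x,\ i\sqrt{|x|^2-t}\;e\bigr): x\in\R^2,\ e\in S^1\subset\R^2\bigr\},\\
H^\beta_t&=\bigl\{\bigl(\sqrt{|y|^2+t}\;e,\ iy\bigr): y\in\R^2,\ e\in S^1\subset\R^2\bigr\}.
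\end{align*}
These belong to the known family of torus-invariant special Lagrangians in $V_t$; see \cite{IM}.

\begin{lemma}\label{lem:tori}
The sets $H^\alpha_t$ and $H_t^\beta$ are disjoint smooth copies of $\R^2\times S^1$ in $V_t$, with meridians $\alpha$ and $\beta$ respectively. For $r\gg s$, each is the image under $\Psi_t$ of a normal graph over $\mathcal C$ of size $O(s^3r^{-2})$. On each of them $\Omega_t^V$ is real, and $d^ck_t$ is the differential of an $\mathrm{SO}(2)^2$-invariant function.
\end{lemma}

\begin{proof}
The square roots never vanish, because $t\notin\R$. The function $z_1^2+z_2^2$ is real on $H^\alpha_t$ and nowhere real on $H^\beta_t$. From now on we treat $H_t^\alpha$, the other case being symmetric.

Put $\rho=\sqrt{|x|^2-t}$ and $e=(\cos\phi,\sin\phi)$. The asymptotics follow from $\rho=|x|(1+O(s^3r^{-3}))$. Substitution gives $\Omega_t^V=-dx_1\wedge dx_2\wedge d\phi$. Finally, $d^ck_t$ is a function of $|z|^2$ times $\im\sum\bar z_j\,dz_j=\im(\bar\rho\,d\rho)$. So it is a function of $|x|^2$ times $d|x|^2$.
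\end{proof}

\subsection{Real nodal families}

\begin{definition}
A \emph{real nodal family} is a smooth complex fourfold $\cX$ with a projective map $t$ onto a disc about $0\in\C$, having connected fibres $X_t$ and trivial relative canonical bundle, together with an antiholomorphic involution $\sigma$ such that $t\circ\sigma=\bar t$. We require that:
\begin{enumerate}
\item[(i)] the critical points of $t$ lie in $X_0$, are fixed by $\sigma$, and are nondegenerate, with Hessian of signature $(2,2)$ on the fixed set of $\sigma$;
\item[(ii)] the set $L$ of smooth points of $X_0$ fixed by $\sigma$ is connected.
\end{enumerate}
\end{definition}

Fix a relatively ample line bundle with a curvature form $\varpi$ such that $\sigma^*\varpi=-\varpi$. For $t\ne0$, let $\omega_t$ be Yau's Ricci-flat K\"ahler form in the class $[\varpi|_{X_t}]$. Fix also a relative holomorphic volume form $\Omega_t$ with $\sigma^*\Omega_0=\bar\Omega_0$. We use the following result.

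\begin{theorem}[\cite{EGZ}, \cite{HS}]\label{thm:HS}
There is a unique Ricci-flat K\"ahler form $\omega_0=\varpi+dd^c\phi_0$ on the smooth part of $X_0$ with $\phi_0$ bounded. For each node there are $\lambda>0$ and a biholomorphism $P$ from the germ $(V_0,0)$ to the germ of $X_0$ at the node, such that $P^*\omega_0-dd^cr^2=O(r^\lambda)$.
\end{theorem}

By uniqueness $\sigma^*\omega_0=-\omega_0$, and $\phi_0$ is $\sigma$-invariant. Hence $\varpi$, $d^c\phi_0$ and $\im\Omega_0$ all vanish on $L$.

\begin{lemma}\label{lem:normal}
After changing $\varpi$ within its class, and $\phi_0$ accordingly, we may assume the following for some $\lambda\in(0,1)$. Near each node there are coordinates $z$ on $\cX$ in which $t=\sum z_j^2$, the involution is \eqref{eq:sigma}, $\varpi=0$, and
$$\phi_0=c\,r^2+v,\qquad c>0,\quad v=O(r^{2+\lambda}),\quad v\circ\sigma=v .$$
\end{lemma}

\begin{proof}
The real analytic Morse lemma gives coordinates with the required $t$ and $\sigma$. In them $P$ is an automorphism of the germ $(V_0,0)$. It extends to $\C^4$, its linear part lies in $\C^*\cdot\mathrm O(4,\C)$, and the higher terms have relative size $O(r^{3/2})$. So, after a change of coordinates in $\mathrm O(4,\C)$, we have $\omega_0=c\,dd^cr^2+O(r^\lambda)$ with $\lambda<1$.

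In the new coordinates $\sigma$ is still antilinear. It preserves the metric of $\omega_0$, hence the cone metric. Therefore it preserves $|z|^2$ on $V_0$, and so on $\C^4$. Thus $\sigma(z)=B\bar z$ for an involution $B\in \mathrm O(4,\C)\cap\mathrm U(4)=\mathrm O(4)$. A real orthogonal change of coordinates restores \eqref{eq:sigma}.

Write $\omega_0=dd^c(cr^2+v_0)$ with $v_0$ bounded. Then $\Delta v_0=O(r^\lambda)$ on the cone. After decreasing $\lambda$, separation of variables writes $v_0$ as the sum of a function $v=O(r^{2+\lambda})$ and homogeneous harmonic functions of degrees in $[0,2]$. The latter are pluriharmonic, since $dd^cv_0$ decays. We discard them and average $v$ over $\sigma$.

A punctured neighbourhood of the node is simply connected, and $X_0$ is normal. So a pluriharmonic function on it is the real part of a holomorphic function which extends to $\cX$. Consequently $cr^2+v-\phi_0$ extends to a smooth $\sigma$-invariant local potential $\rho$ of $\varpi$ on $\cX$. Replace $\varpi$ by $\varpi-dd^c(\chi\rho)$ and $\phi_0$ by $\phi_0+\chi\rho$, for an invariant cut-off function $\chi$.
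\end{proof}

In these coordinates $L$ coincides with $\mathcal C\setminus\{0\}$. So each end of $L$ has a torus as cross-section, with two distinguished slopes.

\begin{definition}
A closed $3$-manifold $Y$ is \emph{carried} by $L$ if the complement of some link in $Y$ is a finite covering of $L$, in such a way that each meridian of the link maps with degree one onto one of the two slopes at the corresponding end.

For a given node and slope, add up the degrees of the boundary tori of the covering which are filled along that slope. If one of these sums is coprime to the degree of the covering, we say that $Y$ is carried \emph{primitively}.
\end{definition}

\begin{remark}\label{rem:moves}
A finite covering of a carried manifold is carried, because meridians lift to meridians. Also, if the boundary torus of a component of the link maps with degree one, then refilling it along the other slope gives another carried manifold.
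\end{remark}

\section{The gluing theorem}\label{sec:gluing}

Fix a real nodal family, and let $t=is^3$ with $s>0$ small. Extend $r$ to a smooth positive function on the complement of the nodes in $\cX$. Choose $r_0$ so small that $\{r\le3r_0\}$ lies in the charts of Lemma \ref{lem:normal}. Extend $\Psi_t$ to a smooth trivialisation of the family over $X_0\cap\{r\geq r_0\}$. All errors will be measured by the function
$$E:=s^3r^{\lambda-3}\le s^\lambda .$$
It is the product of $r^\lambda$, the deviation of $X_0$ from the cone, and $s^3r^{-3}$, the deviation of $V_t$ from the cone.

\subsection{The Laplacian and the Ricci-flat metric}

Let $\|f\|_{k,\delta}$ be the usual weighted H\"older norm. It is the supremum of $r^{-\delta}$ times the $C^{k,1/2}$-norm of $f$ on balls of a fixed small radius in the metric $r^{-2}g$.

Consider closed connected Riemannian $n$-manifolds $(Z_s,g)$, $n\ge3$, with weight functions $r\ge s$ and bounded geometry at scale $r$. Assume that, as $s\to0$, the rescalings by $r(z_s)^{-1}$ about any points $z_s$ subconverge smoothly to one of the following, with $r/r(z_s)$ converging to a radius function:
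\begin{enumerate}
\item[(a)] a multiple of a fixed connected manifold $Z_0$, whose completion is compact with conical singularities, if $r(z_s)\not\to0$;
\item[(b)] a cone without its vertex, if $s\ll r(z_s)\to0$;
\item[(c)] a complete asymptotically conical manifold, if $r(z_s)/s$ is bounded.
\end{enumerate}

\begin{lemma}\label{lem:laplace}
Let $2-n<\delta<0$ and $k\geq 0$. For small $s$, every $h$ on $Z_s$ of mean zero is $\Delta f$ for a function $f$, linear in $h$, with $\|f\|_{k+2,\delta}\le \mathrm{const}\cdot\|h\|_{k,\delta-2}$. The constant is independent of $s$.
\end{lemma}

\begin{proof}
Normalise $f$ to have mean zero over a fixed ball in $Z_0$. By Schauder estimates it suffices to bound $\sup r^{-\delta}|f|$. If the bound fails, rescaling about maximum points gives a nonzero harmonic function which is $O(r^\delta)$ on one of the three limits.

Homogeneous harmonic functions on a cone have degree $\ge0$ or $\le2-n$. This excludes (b). In case (a) it shows that the function is bounded, hence constant, hence zero by the normalisation. In case (c) the function tends to zero at infinity, so it vanishes by the maximum principle.
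\end{proof}

Let $\chi$ be a smooth function equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. On $X_t$ define
$$\phi_t=c\,k_t+\chi(r/s)\,v\circ\Psi_t^{-1}\quad (r\le r_0),\qquad \phi_t=\phi_0\circ\Psi_t^{-1}\quad(r\ge2r_0).$$
For $r_0\le r\le 2r_0$ the two expressions differ by $O(s^3)$, and we interpolate between them.

\begin{prop}\label{prop:metric}
For small $s$ we have $\omega_t=\varpi+dd^c(\phi_t+u_t)$ with $u_t=O(r^2E)$.
\end{prop}

\begin{proof}
For small $r_0$ and $s$, the form $\tilde\omega=\varpi+dd^c\phi_t$ is K\"ahler. Scale $\Omega$ so that $\omega_0^3/6=\frac i8\Omega_0\wedge\bar\Omega_0$. We claim that
\begin{equation}\label{eq:volume}
\tilde\omega^3/6=(1+O(E))\,\tfrac i8\Omega_t\wedge\bar\Omega_t .
\end{equation}
For $r\ge r_0$ this is clear. Near a node $\Omega_t=h\,\Omega_t^V$, with $h$ holomorphic and nonzero on $\cX$. For $r\le4s$ the data differ from the exact solution $(c\,dd^ck_t,h(0)\Omega_t^V)$ by $O(s^\lambda)$, which is $O(E)$ there.

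In the remaining region, pull back by $\Psi_t$. We may replace $h\circ\Psi_t$ by $h$, at a cost $O(s^3r^{-3/2})=O(E)$. The relative error in \eqref{eq:volume} is then a smooth function $\mathcal F(A,B)$ of two groups of tensors on the cone. The group $A=O(r^\lambda)$ consists of $h-h(0)$ and the rescaled $2$-jet of $v$. The group $B=O(s^3r^{-3})$ records the difference between the structures of $V_t$ and $V_0$. Since $X_0$, $V_t$ and $V_0$ are exact solutions,
$$\mathcal F(A,0)=\mathcal F(0,B)=\mathcal F(0,0)=0 .$$
So $\mathcal F(A,B)$ is a mixed second difference, and is $O(|A||B|)=O(E)$. This proves the claim.

Since $\int_{X_t}E=O(s^3)$, multiplying $\Omega_t$ by a positive constant $1+O(s^3)$ makes the total volumes in \eqref{eq:volume} equal. We do so from now on. The Monge--Amp\`ere equation for $\tilde\omega+dd^cu$ becomes $\Delta u=h_t+Q(u)$. Here $h_t=O(E)$, the term $Q$ is quadratic and cubic in $dd^cu$, and both have mean zero.

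Apply Lemma \ref{lem:laplace} with $n=6$ and $\delta=\lambda-1$. We have $\|h_t\|_{k,\delta-2}=O(s^3)$. On a ball $\|u\|_{k+2,\delta}\le\mathrm{const}\cdot s^3$ we have $|dd^cu|=O(s^\lambda)$, so $Q$ has Lipschitz constant $O(s^\lambda)$. The contraction principle gives a solution in this ball, and Schauder estimates bound its higher derivatives. By uniqueness, the resulting metric is $\omega_t$.
\end{proof}

\subsection{Special Lagrangian corrections}

Let $Y$ be carried by $L$, with covering map $\pi$. We define an approximate solution $\iota_t:Y\to X_t$. Over $L\cap\{r\ge2r_0\}$, put $\iota_t=\Psi_t\circ\pi$.

Now consider a component of the link whose meridian maps to $\alpha$, say. The covering of its boundary torus corresponds to a subgroup of $\Z\alpha\oplus\Z\beta$ which contains $\alpha$. It therefore extends to an \emph{unbranched} covering of the solid torus $H^\alpha_t\cap\{r\le r_0\}$. We take this covering as $\iota_t$ near the component. By Lemma \ref{lem:tori} the two definitions differ by $O(s^3)$ for $r_0\le r\le2r_0$, and we interpolate.

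The induced metrics on $Y$ satisfy the hypotheses of Lemma \ref{lem:laplace}, with $Z_0$ the complement of the link. Constants may now depend on $Y$.

\begin{lemma}\label{lem:error}
We have $\iota_t^*\im\Omega_t=O(E)$, and $\iota_t^*\omega_t=d\mu$ for a $1$-form $\mu=O(rE)$.
\end{lemma}

\begin{proof}
For $r\ge r_0$ the first estimate holds because $\im\Omega_0$ vanishes on $L$. For $r\le r_0$, Lemma \ref{lem:tori} gives $\iota_t^*\im\Omega_t=(\im h)\,\iota_t^*\Omega^V_t$. The function $h$ is real on $\mathcal C$, and the solid tori lie within Euclidean distance $O(|t|/|z|)$ of $\mathcal C$. So $\im h=O(s^3r^{-3/2})=O(E)$.

For the second estimate we use Proposition \ref{prop:metric} term by term. First, $d^cu_t=O(rE)$. Next, $\varpi$ vanishes on $L$ and near the nodes. Applying the homotopy formula to a short homotopy in $\cX$ from $\pi$ to $\iota_t$ gives a primitive of $\iota_t^*\varpi$ which is $O(s^3)$ and vanishes near the nodes.

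It remains to treat $\iota_t^*d^c\phi_t$. It is $O(s^3)$ for $r\ge r_0/2$, since $d^c\phi_0$ vanishes on $L$. For $r\le r_0$, the term containing $v$ is $O(r^{1+\lambda}\cdot s^3r^{-3})=O(rE)$, since $d^cv$ vanishes on $\mathcal C$. By Lemma \ref{lem:tori} the term $c\,\iota_t^*d^ck_t$ is exact, say $df_0$. As $d^cr^2$ vanishes on $\mathcal C$, we may take $f_0=O(s^3)$ for $r_0/2\le r\le r_0$. Cut $f_0$ off in that region, and subtract its differential from the sum of all the terms above. The result is the required $\mu$.
\end{proof}

\begin{theorem}\label{thm:gluing}
Let $Y$ be carried by the real locus $L$ of a real nodal family. Then, for all small $\tau>0$, there is a special Lagrangian immersion $Y\to(X_{i\tau},\omega_{i\tau},\Omega_{i\tau})$. If $Y$ is carried primitively, this immersion is generically injective.
\end{theorem}

\begin{proof}
We first make $\iota_t$ Lagrangian. On $\{|\eta|<\epsilon r\}\subset T^*Y$, for a small fixed $\epsilon$, consider the local diffeomorphism $\Theta_0(y,\eta)=\exp_{\iota_t(y)}(J\,d\iota_t(\eta^\sharp))$. With the appropriate sign of the canonical symplectic form, Lemma \ref{lem:error} gives
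$$|\Theta_0^*\omega_t-\omega_{\rm can}|\le\mathrm{const}\cdot(E+|\eta|/r).$$
By the fibrewise homotopy formula this difference is $d(\mu+\mu')$, where $\mu'$ vanishes on the zero section and $|\mu'|\le\mathrm{const}\cdot|\eta|(E+|\eta|/r)$.

The Moser vector field of this primitive is $O(rE)$ along the zero section and has uniformly bounded derivatives at scale $r$. So its flow exists for unit time on a smaller neighbourhood $\{|\eta|<\epsilon' r\}$. We obtain there a local diffeomorphism $\Theta$, uniformly controlled at scale $r$, with $\Theta^*\omega_t=\omega_{\rm can}$. Its restriction to the zero section differs from $\iota_t$ by $O(rE)$. For small functions $f$ on $Y$, the immersions $\Theta\circ df$ are Lagrangian.

Orient $Y$ by the nowhere vanishing form $\iota_t^*\real\Omega_t$, and put $\vartheta=\arg\int_Y\iota_t^*\Omega_t$. Since $\lambda>0$ we have $\int_YE=O(s^3)$, so $\vartheta=O(s^3)$. Define
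$$\mathcal P(f)=*\,(\Theta\circ df)^*\im(e^{-i\vartheta}\Omega_t).$$
By Stokes' theorem, $\mathcal P(f)$ has mean zero for every $f$. By Lemma \ref{lem:error}, $\mathcal P(0)=O(E)$. McLean's computation \cite{Mc} shows that the linearisation at $0$ is $\pm\Delta f$, up to terms $O(E)\nabla^2f+O(E/r)\nabla f$. The remainder is at least quadratic in $(\nabla f/r,\nabla^2f)$, with uniform bounds.

Apply Lemma \ref{lem:laplace} with $n=3$ and $\delta=\lambda-1\in(-1,0)$. On a ball $\|f\|_{k+2,\delta}\le\mathrm{const}\cdot s^3$, the map $\mathcal P\mp\Delta$ has Lipschitz constant $O(s^\lambda)$. The contraction principle gives $f$ in this ball with $\mathcal P(f)=0$, and $f$ is smooth by elliptic regularity. Then $\iota=\Theta\circ df$ is special Lagrangian, and at scale $r$ it is $O(s^\lambda)$-close to $\iota_t$ in $C^1$.

Being minimal, $\iota$ is real analytic for a suitable analytic structure on $Y$. Identifying the points of $Y$ which have the same image germ, we factor $\iota$ as a covering of some degree $m$ followed by a generically injective immersion. So $m$ divides the number of points in every finite preimage under $\iota$.

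A small disc transverse to $\Psi_t(L)$ in the region $r>2r_0$ has $\deg\pi$ preimages. Next take a disc transverse to the core of $H_t^\alpha$, of radius a small multiple of $s$. It stays away from $H^\beta_t$, by Lemma \ref{lem:tori}. Its number of preimages is thus the total degree of the tori filled along $\alpha$ at that node. The same holds for $\beta$. If $Y$ is carried primitively, it follows that $m=1$.
\end{proof}

\section{A universal real locus and applications}\label{sec:universal}

Our real locus will be the double of the exterior of a graph in $\R\PP^3$. The graph consists of a twisted cubic and an arc which hooks around itself. It must be cut out in low degree, for the double cover to be Calabi--Yau.

\subsection{A graph in projective space}

Let $\R\PP^3=(\C^2\setminus\{0\})/\R^*$, with coordinates $(u,v)$, and let $U$ be the line $v=0$. Off $U$ we write $(u,v)=(\zeta,e^{ix})$, where $(\zeta,x)\sim(-\zeta,x+\pi)$. Consider the three closed curves
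\begin{align*}
C:&\quad \zeta^3=e^{ix},\\
\ell:&\quad \zeta=\ell(x):=\cos x+\tfrac i3\sin x,\\
C':&\quad \zeta=c(x):=\ell(x)+(\cos x+\sin x)\bigl(\kappa-\tfrac i3\bigr),
\end{align*}
where, for a small parameter $\eta>0$,
$$\kappa=\frac{q\varrho+1}{\varrho+i},\qquad \varrho=\frac{\cot x}{\eta},\qquad q=\frac{-1+i}2 .$$
The curve $C$ is the twisted cubic $w\mapsto(|w|^2w,w^3)$, $w\in\C\setminus\{0\}$, and $\ell$ is one of its tangent lines.

\begin{lemma}\label{lem:curves}
For small $\eta$, the following hold.
\begin{enumerate}
\item[(i)] The intersections $\ell\cap C$, $\ell\cap C'$ and $C\cap C'$ are single points, at $x\equiv0$, $-\frac\pi4$ and $\frac\pi2$ modulo $\pi$ respectively. Moreover $|c(x)|<1$ for $-\frac\pi4\le x<\frac\pi2$.
\item[(ii)] There is a real octic $F_0\ge0$, of degree at most $4$ in $u$ and at most $4$ in $\bar u$, with zero set $C\cup\ell\cup C'\cup U$. Its Hessian has rank $2$ at general points of $\ell$ and of $C'$.
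\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\ell(x)|<1$ unless $x\in\pi\Z$. Direct computation gives
\begin{equation}\label{eq:kappa}
\kappa-\frac i3=\frac{(-\frac12+\frac i6)\varrho+\frac43}{\varrho+i}\ne0,\qquad 1-|\kappa|^2=\frac{\varrho(\varrho+2)}{2(\varrho^2+1)} .
\end{equation}
This settles $\ell\cap C$ and $\ell\cap C'$. Next,
$$c(x)=\bigl[(\tfrac12+\tfrac i6)\cos x+q\sin x\bigr]+(\cos x+\sin x)(\kappa-q).$$
The bracket has squared modulus at most $\frac79$, and $\kappa\to q$ as $|\varrho|\to\infty$. So $|c|<1$ for $|\varrho|\ge\varrho_0$, with $\varrho_0$ independent of $\eta$.

For $|\varrho|\le\varrho_0$ we may take $x=\frac\pi2+O(\eta)$. Then $c\to\kappa$ in $C^1$ as a function of $\varrho$, and $c=-i$ exactly at $\varrho=0$. By \eqref{eq:kappa}, $|\kappa|<1$ for $\varrho>0$, and $\kappa$ meets the unit circle only at $\kappa(0)=-i$ and $\kappa(-2)=-1$, transversally. Of these two points only $-i$ is a cube root of $e^{i\pi/2}$. The remaining assertions follow.

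(ii) The form $\Phi_1=2(u^2-\bar uv)-|u|^2+|v|^2$ vanishes on $C$ and on $\ell$. Its real and imaginary parts are independent quadrics containing a twisted cubic, so they meet in a curve of degree $4$. This curve is therefore $C\cup\ell$, with multiplicity one.

Clearing the denominator in $\zeta=c(x)$ gives a form $\Phi_2=(\real v+i\eta\im v)\,u-Q(v,\bar v)$, with $Q$ quadratic. Its zero set is $C'\cup U$, and it has rank $2$ along $C'$. Now $|\Phi_1|^2$ has degree $3$ in each of $u,\bar u$, and $|\Phi_2|^2$ has degree $1$ in each. Take $F_0=|\Phi_1\Phi_2|^2$.
\end{proof}

Let $I$ be the arc which follows $\ell$ for $-\pi\le x\le-\frac\pi4$, and then $C'$ for $-\frac\pi4\le x\le\frac\pi2$. It meets $C$ exactly at its two ends. To identify its isotopy class, we straighten $C$ by the coordinates
$$\xi=\zeta e^{-i(x-2\pi)/3},\qquad y=x/\pi .$$
We call $y$ the \emph{height}. Then
$$\R\PP^3\setminus U=(\C\times\R)/\langle g\rangle,\qquad g(\xi,y)=(e^{2\pi i/3}\xi,\,y+1),$$
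and $C$ lifts to the three vertical lines $\xi^3=1$. For a small $\epsilon>0$, consider the rectangles
\begin{equation}\label{eq:rect}
R_0=\{\xi\in[-\epsilon,1],\ |y|\le\tfrac23\},\qquad R_n=g^nR_0 .
\end{equation}
A \emph{clasp} between two discs is a transverse arc of intersection with one end on the boundary of each. The rectangles $R_n$ and $R_{n+1}$ meet in a clasp along the axis $\xi=0$, and there are no other intersections.

\begin{lemma}\label{lem:arc}
The arc $I$ is isotopic, with its ends sliding on $C$, to the image of the three sides of $R_0$ which do not lie on $\xi=1$.
\end{lemma}

\begin{proof}
Consider graphs $\xi=\xi_0(y)$ over intervals $[y_0,y_1]$ of length strictly between $1$ and $2$. We ask that $\xi_0=1$ at both ends, that $|\xi_0|<1$ in between, and that the graph be disjoint from its translate $\xi_1(y)=e^{2\pi i/3}\xi_0(y-1)$. By Lemma \ref{lem:curves}, $I$ lifts to such a graph over $[-1,\frac12]$. The three sides of $R_0$ also form one, once the horizontal sides are tilted slightly.

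We follow $\arg(\xi_0-\xi_1)$ over the overlap $[y_0+1,y_1]$. Initially $\xi_1=e^{2\pi i/3}$, so we may choose the argument within $90^\circ$ of $300^\circ$. At the end $\xi_0=1$, so the argument is within $90^\circ$ of $360^\circ\cdot j$, for some $j\in\Z$.

The integer $j$ determines the graph up to deformation through such graphs. Indeed, a change of height commuting with $g$ normalises the interval. Over the overlap, $\xi_0$ and $\xi_1$ describe disjoint parts of the arc, and form a path of pairs of distinct points of the disc. The space of such pairs is homotopy equivalent to the circle through $\arg(\xi_0-\xi_1)$, and the allowed initial and final pairs form contractible sets. The rest of the arc is an unconstrained path in the open disc.

For the rectangle, $\xi_1$ first moves radially from $e^{2\pi i/3}$ to $-\epsilon e^{2\pi i/3}$, while $\xi_0=-\epsilon$. The argument decreases from about $300^\circ$, through $180^\circ$, to $150^\circ$. Then $\xi_0$ moves from $-\epsilon$ to $1$, and the argument decreases to about $0$. So $j=0$.

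For $I$ the overlap is $0\le x\le\frac\pi2$, where $\varrho$ decreases from $+\infty$ to $0$. There $\xi_0-\xi_1$ is a positive multiple of $(\kappa-\frac i3)e^{-i(x-2\pi)/3}$. By \eqref{eq:kappa}, the argument of the first factor decreases from about $162^\circ$ to $-90^\circ$. That of the second decreases from $120^\circ$ to $90^\circ$. Again $j=0$.
\end{proof}

\subsection{A double cover of the flag threefold}

The vertical lines define a Seifert fibration of $\R\PP^3$, given by the action $(u,v)\mapsto(e^{i\phi}u,e^{3i\phi}v)$, $\phi\in\R/\pi\Z$. The curves $C$ and $U$ are regular fibres, and the axis $A=\{u=0\}$ has multiplicity $3$.

Remove a thin fibred neighbourhood of $C$, and double the rest along its boundary. The double is Seifert fibred over $S^2$. It contains $A$, $U$, their mirror images $A'$, $U'$, and the closed curve $\gamma$ obtained by doubling the arc of Lemma \ref{lem:arc}.

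\begin{prop}\label{prop:family}
There is a real nodal family, with three nodes and simply connected smooth fibres, such that $L$ is the complement of $U\cup U'\cup\gamma$ in this double. At $U$, one slope has intersection number $2$ with the Seifert fibre and the other has intersection number $1$. The slopes at $U'$ are their mirror images. The slopes at $\gamma$ are its meridian and the double of a parallel arc.
\end{prop}

\begin{proof}
In $\PP^2\times\PP^2$, with the real structure $(a,b)\mapsto(\bar b,\bar a)$, let
$$\mathbb F_t=\{a_1b_1-a_2b_2=t\,a_0b_0\}.$$
For $t\ne0$ this is the flag threefold, with anticanonical bundle $\mathcal O(2,2)$. The variety $\mathbb F_0$ has a single node $o$, at $a=b=[1:0:0]$, and its real locus is $\{|a_1|=|a_2|\}\subset\C\PP^2$. The map $a=[u:v:\bar v]$ identifies this locus with $\R\PP^3$, with $U$ collapsed to $o$. Real forms of bidegree $(k,k)$ on $\mathbb F_0$ correspond to real forms of degree $2k$ on $\R\PP^3$ which have degree at most $k$ in each of $u,\bar u$. In particular $F_0$ is a form of bidegree $(4,4)$.

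Choose general points $m_1\in\ell\setminus I$, $m_2\in C'\setminus I$ and $m_3\in I$. Let $S_j\ge0$ be a Hermitian form in $a$ of rank $2$, with kernel $m_j$. Choose $\rho$ with $|\zeta|<\rho$ on the graph $Z=C\cup\ell\cup C'$, and put
$$G=(\rho^2|v|^2-|u|^2)\,S_1S_2S_3 .$$
This form has bidegree $(4,4)$. It is negative on $U$, and positive on $Z\setminus\{m_1,m_2,m_3\}$.

For small $\varepsilon>0$, the set $\{F_0\le\varepsilon G\}$ is a regular neighbourhood of $Z$, pinched at the three points $m_j$. Indeed, away from these points it is a small sublevel set of the semialgebraic function $F_0/G\ge0$ near $Z$, hence a regular neighbourhood with smooth boundary \cite{Du}. Near $m_j$, choose coordinates in which $F_0=y_1^2+y_2^2$. Then $F_0-\varepsilon G$ has a nondegenerate critical point of signature $(2,1)$ at $m_j$. It is convex on each slice $y_3=\mathrm{const}$, so our set meets these slices in discs, which shrink to a point at $y_3=0$. For $0<\varepsilon'\ll\varepsilon$, put
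$$F=F_0-\varepsilon G+\varepsilon'S_3\,(|u|^2+|v|^2)^3 .$$
This breaks the neighbourhood apart at $m_1$ and $m_2$. The four loose ends retract. So $\{F\le0\}$ is isotopic to a regular neighbourhood of $C\cup I$ pinched at $m_3$, and $F>0$ on $U$.

This description is stable under small real perturbations of $F$ which remain singular at $m_3$. The linear system of $(4,4)$-forms on $\mathbb F_0$ singular at $m_3$ has no other base point, and its real members are Zariski dense. By Bertini's theorem we may therefore assume that the complex surface $\{F=0\}\subset\mathbb F_0$ misses $o$ and has the node $m_3$ as its only singularity. Define $\cX$, in the total space of $\mathcal O(2,2)$ times a small disc, by
\begin{equation}\label{eq:family}
a_1b_1-a_2b_2=t\,a_0b_0,\qquad w^2=F(a,b)+\nu t\,(a_0b_0+a_1b_1+a_2b_2)^4,
\end{equation}
with $\sigma(a,b,w,t)=(\bar b,\bar a,\bar w,\bar t)$.

The fibre $X_0$ has two nodes over $o$ and one over $m_3$, all real of signature $(2,2)$. For all but one value of $\nu\in\R$ the total space is smooth at these points, and we fix such a $\nu$. Then $X_t$ is smooth for small $t\neq0$. The relative canonical bundle is trivial by adjunction. The branch surface is ample in $\mathbb F_t$ and isomorphic to an ample divisor in $X_t$. Two applications of the Lefschetz theorem show that $X_t$ is simply connected.

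The real locus of $X_0$ is the double of $\{F\ge0\}$, with both copies of $U$ collapsed. Near $m_3$ it is a cone $w^2+y_3^2=y_1^2+y_2^2$, in Morse coordinates. Filling along the $(y_1,y_2)$-circle amounts to breaking the neighbourhood at $m_3$ as well. Retracting the two new loose ends, we obtain the double of the exterior of $C$, and the core of the filling is the double of $I$. The other slope, the $(w,y_3)$-circle, is the double of a parallel arc. By Lemma \ref{lem:arc} this gives the description of $L$ and of the slopes at $\gamma$.

At $o$, each slope is a circle on which one of the functions $a_1/a_0=v/u$ and $a_2/a_0=\bar v/u$ is constant while the other winds once. Along a Seifert fibre these functions wind $1$ and $-2$ times. This gives the intersection numbers.
\end{proof}

\subsection{A periodic link in the $3$-sphere}

Let $N$ be obtained from $L$ by filling along the meridian of $\gamma$, and along the slopes of intersection number $2$ at $U$ and $U'$. It is Seifert fibred over a sphere with cone points $A,A',U,U'$ of orders $3,3,2,2$. The reflection preserves the fibration and reverses the orientation, so the Euler number is $e(N)=0$.

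The doubled rectangle $R_0$ is an immersed disc in $N$ bounded by $\gamma$, and it induces the second slope at $\gamma$. Apart from its two small overhangs, it lies over an arc $\Sigma$ joining $A$ to $A'$ in the base. We now describe the pattern formed by its lifts.

Let $T$ be a finite planar tree with vertices of valence $1$ or $3$, coloured alternately black and white. Let $p$ be an odd positive integer, $D$ a disc neighbourhood of $T$, and
$$W=D\times\R/3p\Z .$$
In $W$, we call the annulus over an edge of $T$ a \emph{page}, and the circle over a vertex a \emph{spine}. The family $\Lambda(T,p)$ consists of discs $\Delta(e,n)\subset W$, as follows.
\begin{itemize}
\item The disc $\Delta(e,n)$ is the rectangle of heights $[n-\frac23,n+\frac23]$ in the page over $e$, extended slightly beyond both spines.
\item The height $n\in\Z/3p$ runs over a residue class modulo $3$ which depends on $e$. The three edges at a vertex have different classes.
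\item Near a black spine the discs are arranged like the rectangles \eqref{eq:rect}, and near a white spine like their mirror images.
\end{itemize}
Thus two discs $\Delta(e,n)$ and $\Delta(e',n')$ meet exactly when $e$ and $e'$ are adjacent and $n'=n\pm1$, and then they meet in one clasp.

Fix the Seifert fibration of $S^3$ with one exceptional fibre, of multiplicity $2$, and Euler number $\frac12$. We regard $W$ as a fibred neighbourhood of a regular fibre. Its complement is a solid torus, and the fibred pair $(S^3,W)$ does not depend on $T$ or $p$.

\begin{prop}\label{prop:carry}
The result of $0$-surgery on the boundaries of any $n\geq1$ discs of $\Lambda(T,p)\subset S^3$ is carried by $L$. If $n$ is coprime to $3p$, it is carried primitively.
\end{prop}

\begin{proof}
Attach two half-edges to each leaf of $T$, and glue the result to its mirror image with the colours exchanged. This gives a connected trivalent bipartite graph $\Gamma\subset S^2$ containing $T$; multiple edges are allowed. Any edge outside $T$ may be replaced by a path consisting of an edge, a double edge and an edge. This adds one black vertex and creates a two-sided face. Repeating the operation on a side of that face makes it four-sided. So we can arrange that $\Gamma$ has at least $p+4$ four-sided faces, and that its number $B$ of black vertices is a prime greater than $n$.

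Map $\Gamma$ onto $\Sigma$, sending black vertices to $A$ and white vertices to $A'$. The complement of $\Sigma$ in the base is a disc containing $U$ and $U'$. Map each face with $2k$ sides onto this disc like a Chebyshev polynomial of degree $k$, with $U$ and $U'$ in the role of the values $\pm1$. All critical points in the face are then simple and lie over $\{U,U'\}$. Exactly two points of the face over $\{U,U'\}$ are unramified. If $k$ is odd, one lies over $U$ and one over $U'$. If $k$ is even, both lie over $U$ or both over $U'$, as we choose.

Give these unramified points order $2$. Our map is then an orbifold covering of the base of $N$, of degree $3B$. Pulling back the fibration gives an unbranched covering $N_1\to N$ with $e(N_1)=0$. The exceptional fibres of $N_1$ have multiplicity $2$, and their boundary tori map with degree one.

By Remark \ref{rem:moves} we may refill any of these tori along the other slope, which makes the fibre regular. The two slopes meet each other once and have multiplicities $2$ and $1$, so the Euler number changes by $\pm\frac12$. By mirror symmetry the signs over $U$ and $U'$ are opposite. Say that the sign over $U$ is $+$.

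Let $j$ be the number of faces with even $k$ assigned to $U$, minus the number assigned to $U'$. Only the parity of $j$ is constrained in the range $0\le j\le\frac{p+1}2$. So we can arrange that $j$ is one of $\frac{p\pm1}2$, with faces of both kinds present. Refilling all the exceptional fibres would give Euler number $j$. Instead we leave one of them, over $U$ or $U'$ as appropriate. We obtain a carried manifold $N_2$, fibred over $S^2$ with a single exceptional fibre, of multiplicity $2$, and with $e(N_2)=\frac p2$.

The group $\pi_1(N_2)$ is cyclic of order $p$, generated by the regular fibre. So the universal covering is $S^3$, with the fibration fixed above. It is carried by $L$ with degree $3pB$.

A regular fibre of $N$ has length $3$ in the height $y$, so the part of $S^3$ over $D$ is $W$. The lifts of the doubled rectangle over $T$ form $\Lambda(T,p)$. Their boundaries are lifts of $\gamma$ of degree one, and the second slope is the $0$-framing. By Remark \ref{rem:moves}, the surgered manifold is carried. The tori filled along the second slope of $\gamma$ have total degree $n$, which is coprime to $3pB$ if it is coprime to $3p$.
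\end{proof}

\subsection{Wires and surgery presentations}

Consider a finite family of embedded discs in $S^3$ which meet only in disjoint clasps, and give each boundary the $0$-framing. A \emph{wire} of length $m$ is a sequence of discs $D_0,\dots,D_m$ in which consecutive discs have one clasp, and $D_1,\dots,D_{m-1}$ have no other clasps.

The \emph{core} of the wire is the path from $D_0$ to $D_m$ which runs along each clasp and across each intermediate disc. Along the core there is a field of normal lines, tangent to the even-numbered discs and perpendicular to the odd-numbered ones. Along each clasp we interpolate by a rotation of less than a right angle. We call this field the \emph{twisting}. Two twistings with the same core and the same ends differ by a whole number of half twists.

Suppose $m\ge2$, and slide $\partial D_0$ over $\partial D_2$ along the core. Then $\partial D_1$ becomes a $0$-framed meridian of $\partial D_2$, and these two curves may be erased without changing the surgered manifold \cite[Chapter 5]{GS}. The net effect is to remove $D_1$, and to join $D_0$ to $D_2$ by a band perpendicular to $D_1$. The framing is the one induced by the joined disc. By repetition:
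\begin{itemize}
\item a wire of even length is equivalent to a band from $D_0$ to $D_m$;
\item a wire of odd length is equivalent to a thin finger of $D_0$ which ends in a clasp with $D_m$.
\end{itemize}
In both cases the band or finger follows the core and the twisting. Several wires can be treated in this way at once, provided that those of even length form a forest.

\begin{lemma}\label{lem:graph}
For every closed orientable $3$-manifold $Y$ there is a finite graph $\cG\subset S^3$ of valence at most $3$, with a small disc at each vertex and a parity and a twisting on each edge, with the following property. If the edges are replaced by any wires with these cores, parities and twistings, then $0$-surgery on all the discs gives $Y$.
\end{lemma}

\begin{proof}
By \cite{Ka}, $Y$ is obtained by surgery on a link in $S^3$ whose framings are all even. Like any link, it bounds immersed discs whose only singularities are disjoint clasps. To see this, obtain it from an unlink by crossing changes, each made by pushing a finger of a spanning disc into a clasp. Wherever a finger pierces a disc on its way, push the middle of the finger out over the edge of that disc. This replaces the intersection by two clasps.

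Each self-clasp contributes $\pm2$ to the framing induced by a disc. The unknot bounds a disc with one self-clasp of either sign. Taking boundary sums with such discs, we make the induced framings equal to the given ones.

Finally, shrink each disc onto a thin neighbourhood of a tree of valence at most $3$ which joins its clasp arcs. This is an isotopy of the framed link. The trees provide the even edges of $\cG$, and the clasps provide the odd edges.
\end{proof}

\begin{prop}\label{prop:universal}
Every closed orientable $3$-manifold is obtained by $0$-surgery on the boundaries of $n$ discs of some $\Lambda(T,p)$, with $n$ coprime to $3p$.
\end{prop}

\begin{proof}
We realise the graph $\cG$ of Lemma \ref{lem:graph} by wires in $\Lambda(T,p)$. We must choose discs which have no clasps other than the intended ones, and then match the parities and the twistings.

\emph{Step 1: position of the graph.} The complement of $W$ is a solid torus, so we may isotope $\cG$ into $W$. Pushing an edge across the core of that solid torus changes its intersection number with a meridian disc of $W$ by one. We can therefore arrange that each edge crosses a fixed meridian disc a number of times which has the parity of the edge.

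View $W$ as a thickened annulus, with the fibres vertical. Keeping these parities, put $\cG$ in grid position. This means that its diagram consists of horizontal and vertical segments at distinct levels, and that the vertical segment is in front at every crossing. The latter is achieved by rotating crossings through a right angle. We may assume that the vertices lie on distinct horizontal segments, a third edge leaving vertically. We may also assume that each edge contains a horizontal segment free of vertices.

\emph{Step 2: rows and bridges.} Let $T$ consist of a long \emph{main path} in the planar trivalent tree, together with everything within distance $3$ of it. At a spine, passing from a disc to one of the two discs clasping it raises the height by $1$, and passing to the other lowers it by $1$. Choose the main path so that the successive changes are $+,+,-,-$, periodically. The colours alternate, so each period contains one vertex of each of the types
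$$(\text{black},+),\quad(\text{white},+),\quad(\text{black},-),\quad(\text{white},-).$$
The discs over the main path form $p$ horizontal chains, which we call \emph{rows}. Consecutive rows differ by $3$ in height, and different rows have no clasps with each other. Fix $p$ so large that the horizontal segments of the diagram can be placed in rows which are at least ten apart from each other and from height $0$. We take the meridian disc of Step 1 at height $-\frac12$.

A vertical segment is realised by a \emph{bridge} at a vertex $v$ of the main path. Let $e'$ be the side edge at $v$, and let $e''$ be an edge continuing it to a vertex $v''$ at distance $2$ from the path. From a disc in the first row, step to a disc over $e'$, and then to a disc over $e''$. Climb through consecutive discs around the spine of $v''$, by the appropriate multiple of $3$. Return over $e''$ and $e'$ to the second row.

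The bridge uses only two discs over $e'$, and its other discs do not touch the rows. Each of these two clasps one disc in the intended row and one in an unused adjacent row. We place the bridges at distinct vertices of one type, chosen so that their side edges point to the front. Different bridges then have no clasps with each other.

We have now realised $\cG$ by vertex discs and wires, with the right cores. The discs at the vertices can be matched with the given ones at the cost of changing the twistings. This is because a sphere with at most three marked points has trivial pure mapping class group.

\emph{Step 3: parities.} Moving a horizontal segment by one row changes the parity of its heights. So we may assume that all vertex discs have even height, when heights are represented in $\{0,\dots,3p-1\}$. A clasp changes this representative by $\pm1$, unless it crosses height $-\frac12$. In that case the change is $\pm(3p-1)$, which is even because $p$ is odd. Hence the length of each wire has the parity of its number of crossings with the meridian disc. By Step 1, this is the required parity.

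\emph{Step 4: twistings.} Each wire now differs from the required one by some number of half twists. Measure the twisting of a row against the annulus over the main path. All passages through black spines are congruent, and passages through white spines are their mirror images. So a full period contributes nothing. We may therefore insert as many periods as we like, without changing $p$, the parities or the discrepancies. This gives each wire an arbitrarily long horizontal stretch with no bridges at its vertices.

Within such a stretch we insert a half twist, as follows. At a vertex of type $(\text{black},+)$, climb around the spine through four clasps instead of one. The wire leaves by the same page as before, but one row higher. Six vertices later, at a vertex of type $(\text{black},-)$, descend through four clasps instead of one. The wire is back in its row. Its length has grown by $6$, its core is isotopic to the old one, and no unwanted clasps have appeared.

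Consecutive discs around a spine make an angle of $120^\circ$, and the line field alternates between tangent and perpendicular. So it turns by $120^\circ-90^\circ=30^\circ$ at each clasp. The sense is that of the screw motion $g$ at a black spine, and the opposite at a white spine. This handedness does not depend on the direction of travel. The six additional clasps therefore add exactly one half twist. The same modification at white vertices adds the opposite half twist.

Repeating this, we correct every twisting. By Lemma \ref{lem:graph}, surgery on the chosen discs gives the required manifold.

\emph{Step 5: the number of discs.} Prolong the main path, and add there isolated pairs of clasped discs. Each pair is a split $0$-framed Hopf link, so the surgered manifold is unchanged. Since $3p$ is odd, we can make the total number of discs coprime to $3p$ in this way.
\end{proof}

\subsection{Proof of the main results}

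\begin{proof}[Proof of Theorem A]
Take the family \eqref{eq:family} of Proposition \ref{prop:family}, polarised by the pull-back of $\mathcal O(1,1)$. By Propositions \ref{prop:carry} and \ref{prop:universal}, every closed orientable $3$-manifold is carried primitively by its real locus. Now apply Theorem \ref{thm:gluing}.
\end{proof}

\begin{proof}[Proof of Corollary B]
The threefolds $X_{i\tau}$ are all diffeomorphic, so $M=S^1\times X_{i\tau}$ is a fixed manifold. Given $Y$, take the immersion of Theorem A and the $\gt$-structure \eqref{eq:phi} of the corresponding phase. The kernel of $\dirac$ is given by \eqref{eq:ker}. If $b_1(Y)=0$ it is spanned by $\partial_\theta$, which generates automorphisms of $\varphi$.
\end{proof}

\section*{Afterword}

By McLean's theorem, a closed special Lagrangian is rigid exactly when $b_1=0$. Theorem A therefore determines the diffeomorphism types of rigid immersed special Lagrangians in compact Calabi--Yau threefolds: they are all the rational homology spheres. In particular, rigidity is much more common than curvature positivity can detect. For the associatives \eqref{eq:phi}, the curvature term of the Weitzenb\"ock formula is the Ricci tensor of $Y$. On a hyperbolic homology sphere no metric has nonnegative Ricci curvature, and yet each of them occurs as a rigid associative.

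Three questions remain open. First, the sheets of our immersions lie close together and may cross, and we do not know which $3$-manifolds can be embedded. Second, $\tau_Y$ depends on $Y$. So any finite set of $3$-manifolds is realised in a single $X_{i\tau}$, but we do not know whether one threefold contains them all. Finally, it would be interesting to obtain Corollary B for holonomy exactly $\gt$, or for the nearly parallel structures considered in \cite{MS}.

\end{document}
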